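\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[algo2e,ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\opt}{opt}
\newcommand{\Solve}{\texttt{Solve}}
\newcommand{\Candidates}{\texttt{Candidates}}
\newcommand{\Shrink}{\texttt{Shrink}}

\begin{document}

\title{Exact Maximization of Gross Substitutes Valuations\\ in a Sublinear Number of Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the adaptive complexity of maximizing a gross substitutes valuation exactly. The valuation is a function $v:2^{[n]}\to\R$ to which we have access through value queries, and polynomially many queries can be asked in each round. Given item prices $p$, the goal is to find a set $X$ that maximizes
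\[ v(X)-\sum_{i\in X}p_i\,. \]
The classical greedy algorithm does this in $n$ rounds. Algorithms with few rounds were known only for approximate maximization of monotone valuations.

We show that the linear number of rounds is not necessary. We give a randomized algorithm that finds an exact maximizer in $O(n^{\alpha}\log n)$ rounds, where $\alpha=(\sqrt5-1)/2<0.619$. A best set of size $k$ can be found in $O(k^{\alpha}\log^2 n)$ rounds. The bounds hold for arbitrary real values and for every valuated matroid with finite values.
\end{abstract}

\section{Introduction}

The \emph{adaptive complexity} of a problem measures how well its queries can be parallelized. An algorithm works in rounds. In each round it submits polynomially many queries to an oracle, and these queries may depend only on the answers from earlier rounds. The cost of the algorithm is the number of rounds.

Greedy algorithms are a natural test case for this measure, because each of their choices depends on all previous ones. For linear weights on a matroid, the dependence can be removed: one sorts the elements and asks for the ranks of all prefixes at once. Greedy is also exact for a much richer class of functions, the \emph{gross substitutes} valuations. Here each choice can change the order of all remaining elements, so there is no fixed list to sort. In this work, we ask whether exact maximization can nevertheless be done in a sublinear number of rounds.

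\subsection{Problem Description and Summary of Main Results}

Let $[n]:=\{1,\ldots,n\}$ with $n\ge2$, and let $v:2^{[n]}\to\R$ be a valuation. A set $X$ is \emph{demanded} at prices $p\in\R^n$ if it maximizes $v(X)-\sum_{i\in X}p_i$. Finding such a set is called answering a \emph{demand query}. The valuation satisfies \emph{gross substitutes} if, for all $p\le p'$ and every set $X$ demanded at $p$, some set demanded at $p'$ contains all $i\in X$ with $p_i=p'_i$.

We need only one consequence of this definition. A real-valued function $\omega$ on the $k$-subsets of a finite set $E$ is a (finite) \emph{valuated matroid} of rank $k$ if, for all $k$-subsets $X,Y$ and every $i\in X\setminus Y$, there is a $j\in Y\setminus X$ with
\begin{equation}\label{eq:exc}
\omega(X)+\omega(Y)\le\omega(X-i+j)+\omega(Y+i-j)\,.
\end{equation}
Gross substitutes valuations are $\mathrm{M}^\natural$-concave~\cite{FY03}, and the restriction of an $\mathrm{M}^\natural$-concave function to the sets of any fixed size satisfies~\eqref{eq:exc}, see~\cite{MS99,Murota03}. Adding a linear function preserves~\eqref{eq:exc}.

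Throughout, $\log$ is the binary logarithm and
\[ \alpha:=\frac{\sqrt5-1}{2}=0.6180\ldots \]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $1\le k\le n$. There is a randomized algorithm that, given a value oracle for a finite valuated matroid of rank $k$ on $[n]$, uses
\[ O\big(k^{\alpha}\,\log(2k)\,\log(2n/k)\big) \]
rounds and $O((k^4+kn)\log^2n)$ queries in total. With probability at least $1-n^{-3}$ it returns a $k$-set of maximum value. Otherwise it reports a failure.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $v$ be a gross substitutes valuation on $[n]$. With polynomially many value queries, and with probability at least $1-n^{-2}$, we can
\begin{enumerate}
\item[(1)] answer a demand query exactly in $O(n^{\alpha}\log n)$ rounds, and
\item[(2)] maximize $v$ exactly over the sets of size at most $k$ in $O(k^{\alpha}\log(2k)\log(2n/k))$ rounds, querying only sets of size at most $k$.
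\end{enumerate}
\end{corollary}

To the best of our knowledge, these are the first exact algorithms for these problems with a sublinear number of rounds. They never return a wrong answer. They use the values only by comparing them, so the bounds do not depend on the size or the precision of the numbers.

We do not determine the adaptive complexity. The known lower bounds are at most logarithmic, and it remains open whether polylogarithmically many rounds suffice. We also do not know a deterministic algorithm with $o(n)$ rounds.

\subsection{Origin of the Problem and Related Work}

The gross substitutes condition was introduced by Kelso and Crawford~\cite{KC82}. It guarantees that Walrasian equilibria exist and can be approached by ascending auctions, whose basic step is the demand query. Valuated matroids were introduced by Dress and Wenzel~\cite{DW90}, who showed that a greedy algorithm maximizes them. Fujishige and Yang~\cite{FY03} connected the two notions. We refer to the book of Murota~\cite{Murota03} and the survey of Paes Leme~\cite{PL17}. The greedy algorithm answers a demand query with $O(n^2)$ value queries in $n$ rounds. Choosing a constant number of items at a time by exhaustive search saves only a constant factor in the number of rounds.

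Rounds of matroid queries were studied by Karp, Upfal, and Wigderson~\cite{KUW88}, and rounds of value queries in submodular maximization by Balkanski and Singer~\cite{BS18}. The work closest to ours is that of Kupfer, Qian, Balkanski, and Singer~\cite{KQBS20}. They maximize a monotone gross substitutes function under a cardinality constraint up to a factor $1-\varepsilon$ in $O(\log n)$ rounds, for every constant $\varepsilon>0$. They also prove a nearly logarithmic lower bound for algorithms that query only feasible sets. Their algorithm is approximate, and the function maximized in a demand query is in general not monotone. Part~(2) of Corollary~\ref{cor:main} gives an exact algorithm in their model of feasible queries.

Several of our tools are known. Theorem~\ref{thm:structure} collects standard consequences of the exchange property. Its part~(a) is a form of Shioura's minimizer cut~\cite{Shioura98}. The routine of Section~\ref{sec:shrink} is the sample-and-filter method of Clarkson~\cite{Clarkson95} and of Karger, Klein, and Tarjan~\cite{KKT95}, which Karger~\cite{Karger98} extended to matroids. Lemmas~\ref{lem:uniform} and~\ref{lem:shrink} are proved by backwards analysis, as in the sampling lemma of G\"artner and Welzl~\cite{GW01}. The technique of locating unknown elements only up to pairwise disjoint candidate sets, and resolving these sets later in a batch, is used by Afshani et al.~\cite{AADDLM19} for learning a hidden permutation. What we add is a way to obtain, in one round and in any contraction of a valuated matroid, a small set that is guaranteed to contain many elements of the optimum.

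\section{Preliminaries}

An \emph{instance} is a finite valuated matroid $\omega$ of rank $k$ on a ground set $E$. We call $|E|$ its \emph{size}, $|E|-k$ its \emph{corank}, and the $k$-subsets of $E$ its \emph{bases}.

We may assume that distinct bases have distinct values. To achieve this, we add the linear function $\varepsilon\sum_{i\in X}2^i$ to the input, for a sufficiently small $\varepsilon>0$. The algorithm need not know $\varepsilon$. It only compares values, and it breaks ties according to $\sum_{i\in X}2^i$. We write $\opt(\omega)$ for the unique base of maximum value.

We use three operations on instances.
\begin{itemize}
\item For $F\subseteq E$ with $|F|\le k$, the \emph{contraction} $\omega/F$ is the function $X\mapsto\omega(X\cup F)$ on the $(k-|F|)$-subsets of $E\setminus F$.
\item For $Z\subseteq E$ with $|Z|\ge k$, the \emph{restriction} $\omega|Z$ is the function $\omega$ on the $k$-subsets of $Z$.
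\item The \emph{dual} $\omega^*$ is the function $X\mapsto\omega(E\setminus X)$ on the $(|E|-k)$-subsets of $E$.
\end{itemize}
All three satisfy~\eqref{eq:exc} and have distinct values. A query to any of them is a single query to $\omega$. Contraction does not change the corank. Since all values are finite, \emph{every} set of at most $k$ elements can be contracted.

Clearly $\opt(\omega)=E\setminus\opt(\omega^*)$. If $F\subseteq\opt(\omega)$, then $\opt(\omega)=F\cup\opt(\omega/F)$. If $\opt(\omega)\subseteq Z$, then $\opt(\omega)=\opt(\omega|Z)$.

For a base $S$ and $i\in S$, the \emph{list} of $i$ is the set of its improving replacements,
\[ B_S(i):=\{e\in E\setminus S\mid\omega(S-i+e)>\omega(S)\}\,. \]
For $I\subseteq S$ we put $B_S(I):=\bigcup_{i\in I}B_S(i)$. All lists of $S$ can be found in one round with $1+k(|E|-k)$ queries.

The next theorem is the only place where we use~\eqref{eq:exc}.

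\begin{theorem}\label{thm:structure}
Let $\omega$ be an instance of rank $k$.
\begin{enumerate}
\item[(a)] For every $F\subseteq E$ with $|F|\le k$, we have $\opt(\omega/F)\subseteq\opt(\omega)$.
\item[(b)] For every base $S$, we have $\opt(\omega)\subseteq S\cup B_S(S)$.
\item[(c)] Let $S$ be a base, let $I\subseteq S$, and let $C:=I\cup B_S(I)$. Then the optimum of the instance $(\omega/(S\setminus I))|C$ consists of $|I|$ elements of $C\cap\opt(\omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $O:=\opt(\omega)$.

(a) Let $X:=F\cup\opt(\omega/F)$, and assume that some $e\in\opt(\omega/F)$ is not in $O$. By~\eqref{eq:exc}, there is a $j\in O\setminus X$ with
\[ \omega(X)+\omega(O)\le\omega(X-e+j)+\omega(O+e-j)\,. \]
The base $X-e+j$ contains $F$ and differs from $X$, so its value is smaller than $\omega(X)$. The value of $O+e-j$ is smaller than $\omega(O)$. This is a contradiction.

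(b) Let $e\in O\setminus S$. By~\eqref{eq:exc}, there is an $i\in S\setminus O$ with
\[ \omega(O)+\omega(S)\le\omega(O-e+i)+\omega(S+e-i)\,. \]
Since $\omega(O-e+i)<\omega(O)$, we obtain $\omega(S+e-i)>\omega(S)$, that is, $e\in B_S(i)$.

(c) The instance $\omega':=\omega/(S\setminus I)$ has rank $|I|$, and $I$ is one of its bases. The list of $i\in I$ with respect to this base is $B_S(i)$. Part~(b), applied to $\omega'$, gives $\opt(\omega')\subseteq C$. Hence $\opt(\omega'|C)=\opt(\omega')$, and this set is contained in $O$ by~(a).
\end{proof}

We call the set $C$ in part~(c) a \emph{candidate set}. We stress that in part~(a) the contracted set $F$ is arbitrary. It need not contain a single element of the optimum.

\section{The Randomized Strategy}

We first bound the number of rounds in terms of the size of the instance. Let
\[ g(m):=m^{\alpha}\log(2m)\,. \]

\begin{theorem}\label{thm:solve}
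There is a constant $c$ and a randomized algorithm $\Solve$ with the following properties on every instance $\omega$ of size $m\ge1$.
\begin{enumerate}
\item[(i)] It either returns $\opt(\omega)$ or reports a failure.
\item[(ii)] It uses at most $20\,g(m)$ rounds and at most $c\,m^4$ queries.
\item[(iii)] It fails with probability at most $1/2$.
\end{enumerate}
\end{theorem}

The strategy works in phases. Each phase identifies a set of optimal elements and contracts it. We give an overview of a phase, present its two subroutines, and then prove Theorem~\ref{thm:solve}.

\subsection{A High Level View of a Phase}

By passing to the dual, we may assume that the rank is at least $m/2$. Let $L$ be a parameter that is much smaller than $\sqrt m$.

By Theorem~\ref{thm:structure}(a), we find $L$ optimal elements by contracting an arbitrary set of $k-L$ elements and solving the remaining instance of rank $L$. We would like to solve many such instances in parallel. The difficulty is that all of them may return the same $L$ elements. This could be avoided by contracting the answer to each instance before setting up the next one, but then we would have to solve them one after another.

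We therefore do not wait for the answers. Instead, we contract a \emph{superset} of each answer, namely its candidate set. This is allowed because contracting wrong elements does no harm in Theorem~\ref{thm:structure}(a). The contraction is only temporary, and its sole purpose is to force later instances to return other elements.

For this to be useful, the candidate sets must be small. We show that by sampling random bases we find, in a single round, a base in which $L$ elements have lists of length $O(L)$. These elements give a candidate set of size $O(L^2)$. We can therefore repeat the step $K=\Theta(m/L^2)$ times before the contractions use up half of the rank.

After these $K$ rounds we have $K$ instances of rank $L$ on pairwise disjoint ground sets. We solve all of them in parallel. This yields $KL=\Theta(m/L)$ distinct optimal elements, which we contract permanently. All temporary contractions are undone.

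It takes $O(L)$ phases to halve the size. Ignoring logarithmic factors, the number of rounds thus satisfies $T(m)\approx m/L+L\cdot T(L)$. With $T(m)=m^{\alpha}$ and $L=m^{1-\alpha}$, the two terms are equal precisely if
\begin{equation}\label{eq:golden}
(1-\alpha)(1+\alpha)=\alpha\,,
\end{equation}
which holds for our value of $\alpha$.

\paragraph{Parameters.} A phase on an instance of size $m$ uses
\[ L:=\left\lfloor\frac{m^{1-\alpha}}{\log m}\right\rfloor,\qquad K:=\left\lfloor\frac{m}{24L^2}\right\rfloor,\qquad t:=\lceil10\log m\rceil\,. \]
Instances of size less than a constant $m_0$ are solved by querying all bases. We do not try to optimize constants. Since $1-\alpha<1/2$, we can choose $m_0$ such that all $m\ge m_0$ satisfy
\begin{equation}\label{eq:params}
L\ge2\,,\qquad L\ge\frac{m^{1-\alpha}}{2\log m}\,,\qquad 24L^2\le m\,.
\end{equation}
In particular, $K\ge1$, and hence
\begin{equation}\label{eq:progress}
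\frac{m}{48L}\le KL\le\frac{m}{24L}\,.
\end{equation}
Two further conditions on $m_0$ will arise in Section~\ref{sec:proof}. Algorithm~\ref{alg:solve} gives the details of the strategy.

\begin{algorithm2e}[t]
\textbf{Input:} An instance $\omega$ of rank $k$ on a ground set $E$ of size $m$.\\
\lIf{$m<m_0$}{query all bases and \Return the best one}
\lIf{$k<m/2$}{\Return $E\setminus\Solve(\omega^*)$\label{line:dual}}
$G\leftarrow\emptyset$ \tcp*{the temporarily contracted elements}
\For{$j=1,\ldots,K$}{
 $(S,I,C_j)\leftarrow\Candidates(\omega/G,m,L)$\label{line:cand}\;
 $\omega_j\leftarrow\big(\omega/(G\cup(S\setminus I))\big)|C_j$ \tcp*{stored, but not yet solved}
 $G\leftarrow G\cup C_j$\;
}
In parallel for $j=1,\ldots,K$: $P_j\leftarrow\Shrink(\omega_j,t)$\label{line:shrink}\;
$F\leftarrow P_1\cup\ldots\cup P_K$\label{line:F}\;
\Return $F\cup\Solve(\omega/F)$\label{line:tail}\;
\caption{The strategy $\Solve(\omega)$. It fails if a call in line~\ref{line:dual}, \ref{line:cand}, \ref{line:shrink}, or~\ref{line:tail} fails.}
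\label{alg:solve}
\end{algorithm2e}

\subsection{Finding a Candidate Set}

The first subroutine rests on the fact that the length of a list in a random base has the same distribution for every instance.

\begin{lemma}\label{lem:uniform}
Consider an instance of rank $k\ge1$ and corank $d$. Let $S$ be a uniformly random base, and let $i$ be a uniformly random element of $S$. Then $|B_S(i)|$ is uniformly distributed on $\{0,1,\ldots,d\}$.
\end{lemma}

\begin{proof}
Condition on the set $H:=S-i$. Then $i$ is uniformly distributed among the $d+1$ elements of $E\setminus H$. The $d+1$ values $\omega(H+e)$, $e\in E\setminus H$, are distinct, and $|B_S(i)|$ is the number of them that exceed $\omega(H+i)$.
\end{proof}

\begin{algorithm2e}[t]
Draw $\lceil3(m/L)\ln m\rceil$ bases of $\omega'$ independently and uniformly at random\;
In one round, determine all lists of all these bases\;
\If{one of these bases, $S$, has at least $L$ elements $i$ with $|B_S(i)|<6L$}{
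 Let $I$ consist of $L$ such elements\;
 \Return $(S,\,I,\,I\cup B_S(I))$\;
}
Report a failure\;
\caption{The subroutine $\Candidates(\omega',m,L)$. Bases and lists are those of $\omega'$.}
\label{alg:cand}
\end{algorithm2e}

\begin{lemma}\label{lem:cand}
Let $m\ge8L\ge8$, and let $\omega'$ be an instance of size at most $m$, rank at least $m/4$, and corank at most $m/2$. Then $\Candidates(\omega',m,L)$ uses one round and $O(m^3\log(m)/L)$ queries. The candidate set that it returns has at most $6L^2$ elements. It fails with probability at most $m^{-3}$.
\end{lemma}

\begin{proof}
Each base needs at most $m^2$ queries, and a returned candidate set has at most $L+L(6L-1)=6L^2$ elements.

Let $k'$ be the rank and $d$ the corank of $\omega'$. For a uniformly random base $S$, let $Y$ be the number of $i\in S$ with $|B_S(i)|<6L$. We have $k'\ge m/4$ and $d+1\le3m/4$. Lemma~\ref{lem:uniform} thus gives
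\[ \Ex[Y]=k'\cdot\min\left\{1,\frac{6L}{d+1}\right\}\ge\min\left\{\frac m4,\;\frac m4\cdot\frac{6L}{3m/4}\right\}=2L\,. \]
Since $Y\le m$, we also have $\Ex[Y]\le L+m\Pr[Y\ge L]$. Hence $\Pr[Y\ge L]\ge L/m$. The probability that none of the sampled bases has $Y\ge L$ is at most $(1-L/m)^{3(m/L)\ln m}\le m^{-3}$.
\end{proof}

\subsection{Shrinking the Ground Set}\label{sec:shrink}

The instances $\omega_j$ have rank $L$, but their size can be as large as $6L^2$. A direct recursive call would be too expensive. The second subroutine reduces an instance of rank $k$ to a few instances of size at most $8k$.

\begin{algorithm2e}[t]
\textbf{Input:} An instance $\omega$ of rank $k\ge1$ on $E$, and a number $t$ of trials.\\
\While{$|E|>8k$}{
 \For{each of $t$ independent trials, in parallel,}{
  Choose a set $R\subseteq E$ of size $8k$ uniformly at random\;
  $X\leftarrow\Solve(\omega|R)$, and abandon the trial if this call fails\;
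  In one round, determine $Z:=X\cup B_X(X)$, where the lists are those of $\omega$\;
 }
 \lIf{no trial gives a set $Z$ with $|Z|\le|E|/2$}{report a failure}
 For one such set $Z$, let $\omega\leftarrow\omega|Z$ and $E\leftarrow Z$\;
}
Run $t$ independent copies of $\Solve(\omega)$ in parallel\;
\Return the answer of any copy that succeeds, and report a failure if there is none\;
\caption{The subroutine $\Shrink(\omega,t)$.}
\label{alg:shrink}
\end{algorithm2e}

\begin{lemma}\label{lem:shrink}
Let $\omega$ be an instance of rank $k\ge1$ and size $s$, and let $h:=\log(2s/k)$. Assume that the assertions of Theorem~\ref{thm:solve} hold for all instances of size at most $8k$. Then $\Shrink(\omega,t)$ either returns $\opt(\omega)$ or reports a failure. It uses at most
\[ h\,(20\,g(8k)+1)\ \text{ rounds}\qquad\text{and}\qquad h\,t\,\big(c\,(8k)^4+2ks\big)\ \text{ queries}, \]
and it fails with probability at most $h\,(3/4)^t$.
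\end{lemma}

\begin{proof}
By Theorem~\ref{thm:structure}(b), every set $Z$ computed by the routine contains $\opt(\omega)$. The restrictions therefore do not change the optimum, and any returned answer is correct.

Call each iteration of the while-loop, as well as the final step, a \emph{stage}. If the loop is entered $j\ge1$ times, then $s/2^{j-1}>8k$. Hence there are at most $h$ stages. Each of them uses at most $20\,g(8k)+1$ rounds and at most $t(c(8k)^4+2ks)$ queries.

It remains to show that each trial succeeds with probability at least $1/4$. For the final step this holds by assumption. Consider a trial within the loop, and let $X:=\opt(\omega|R)$. Note that $X$ and $Z$ are determined by $R$.

Let $e\in B_X(X)$. Then some base within $X+e$ is better than every base within $R$. Consequently, $e\notin R$ and $e\in\opt(\omega|(R+e))$. Now let $e$ be a uniformly random element of $E\setminus R$. Conditioned on the set $R+e$, the element $e$ is uniformly distributed among its $8k+1$ elements, and exactly $k$ of these belong to $\opt(\omega|(R+e))$. It follows that
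\[ \Ex\big[|B_X(X)|\big]\le(|E|-8k)\cdot\frac{k}{8k+1}\le\frac{|E|}{8}\,. \]
By Markov's inequality, $|B_X(X)|\le|E|/4$ holds with probability at least $1/2$. In this case $|Z|\le k+|E|/4\le|E|/2$. Conditioned on any choice of $R$, the call of $\Solve$ succeeds with probability at least $1/2$. Thus the trial succeeds with probability at least $1/4$, and a stage fails with probability at most $(3/4)^t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:solve}}\label{sec:proof}

We prove (i), (ii), and (iii) together by induction on $m$. Let $c:=2^{m_0}$. For $m<m_0$, the algorithm uses one round and at most $c$ queries, and it does not fail. So let $m\ge m_0$. Line~\ref{line:dual} asks no queries and leads to an instance of the same size and of rank greater than $m/2$. We may thus assume $k\ge m/2$. We prove (i) and (ii) here, and we prove (iii) in Section~\ref{sec:failures}.

\paragraph{Correctness.} Suppose that the first $j-1$ calls of $\Candidates$ have succeeded and returned sets of size at most $6L^2$. Then $|G|\le6L^2K\le m/4$ at the time of the $j$th call. The instance $\omega/G$ therefore has rank at least $m/4$ and corank $m-k\le m/2$. Also, $8L\le m$ by~\eqref{eq:params}. Hence Lemma~\ref{lem:cand} applies to the $j$th call, and by induction on $j$ to all calls.

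The set $C_j$ lies in the ground set of $\omega/G$, where $G=C_1\cup\ldots\cup C_{j-1}$. The sets $C_1,\ldots,C_K$ are thus pairwise disjoint. We apply Theorem~\ref{thm:structure}(c) to $\omega/G$ and then Theorem~\ref{thm:structure}(a) to $\omega$. This shows that $\opt(\omega_j)$ consists of $L$ elements and that
\[ \opt(\omega_j)\subseteq C_j\cap\opt(\omega/G)\subseteq C_j\cap\opt(\omega)\,. \]

Each $\omega_j$ has rank $L$, and $8L<m$. By the induction hypothesis, Lemma~\ref{lem:shrink} applies to $\omega_j$, with $h\le\log(12L)\le\log m$. If no failure occurs, then $P_j=\opt(\omega_j)$ for all $j$. The set $F$ in line~\ref{line:F} then consists of exactly $KL$ elements of $\opt(\omega)$. By~\eqref{eq:progress}, the instance $\omega/F$ has size
\begin{equation}\label{eq:newsize}
m':=m-KL\le m\Big(1-\frac1{48L}\Big)\,,
\end{equation}
and $m'\ge1$. Assertion~(i) now follows from the induction hypothesis for $\omega/F$.

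\paragraph{Number of rounds.} We have $(1-x)^{\alpha}\le1-\alpha x$ for $x\in[0,1]$. Together with~\eqref{eq:newsize} this gives
\begin{equation}\label{eq:drop}
g(m)-g(m')\ge\big(m^{\alpha}-(m')^{\alpha}\big)\log(2m)\ge\frac{\alpha}{48}\cdot\frac{g(m)}{L}\ge\frac{g(m)}{80L}\,.
\end{equation}
The call in line~\ref{line:tail} uses at most $20\,g(m')$ rounds. By~\eqref{eq:drop}, it is enough to show that the phase before it uses at most $g(m)/(4L)$ rounds.

The calls of $\Candidates$ use $K$ rounds. By~\eqref{eq:params} we have $m/L\le2m^{\alpha}\log m\le2g(m)$, and hence
\[ K\le\frac{m}{24L^2}\le\frac{g(m)}{12L}\,. \]
The calls of $\Shrink$ run in parallel. Since $8^{\alpha}\le4$ and $16L\le m$, Lemma~\ref{lem:shrink} bounds their number of rounds by
\[ \log m\cdot21\,g(8L)\le84\,L^{\alpha}\log^2m\,. \]
The definition of $L$ and~\eqref{eq:golden} give $L^{1+\alpha}\le m^{\alpha}/(\log m)^{1+\alpha}$. Therefore,
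\[ 84\,L^{\alpha}\log^2m\le\frac{84\,m^{\alpha}(\log m)^{1-\alpha}}{L}\le\frac{84}{(\log m)^{\alpha}}\cdot\frac{g(m)}{L}\,. \]
We require $m_0$ to be so large that $84/(\log m_0)^{\alpha}\le1/6$. The phase then uses at most $(\frac1{12}+\frac16)\,g(m)/L=g(m)/(4L)$ rounds, as desired.

\paragraph{Number of queries.} By~\eqref{eq:newsize} we have $m^4-(m')^4\ge m^3(m-m')\ge m^4/(48L)$. It is thus enough to show that the phase asks at most $c\,m^4/(48L)$ queries. By Lemmas~\ref{lem:cand} and~\ref{lem:shrink}, it asks at most
\[ K\cdot O\Big(\frac{m^3\log m}{L}\Big)+K\cdot O\big(c\,L^4\log^2m\big)
=\frac{c\,m^4}{L}\cdot O\Big(\frac{\log m}{L^2}+\frac{L^3\log^2m}{m^3}\Big) \]
queries, where the hidden constants depend neither on $c$ nor on $m_0$. The last factor tends to zero as $m\to\infty$. Our final requirement on $m_0$ is that this factor is at most $1/48$ for all $m\ge m_0$. This proves~(ii).

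\subsection{Failures}\label{sec:failures}

We first bound the probability that a single phase fails.

\begin{lemma}\label{lem:phase}
Let $m\ge m_0$, and assume that the assertions of Theorem~\ref{thm:solve} hold for all instances of size less than $m$. On any instance of size $m$ and rank at least $m/2$, the probability that a call in line~\ref{line:cand} or line~\ref{line:shrink} of Algorithm~\ref{alg:solve} fails is at most $m^{-2}$.
\end{lemma}

\begin{proof}
Every call uses fresh random bits, so Lemmas~\ref{lem:cand} and~\ref{lem:shrink} apply conditioned on the earlier outcomes. A call of $\Candidates$ fails with probability at most $m^{-3}$. Since $(3/4)^{10}<1/16$, we have $(3/4)^t\le m^{-4}$. A call of $\Shrink$ therefore fails with probability at most $m^{-4}\log m\le m^{-3}$. There are at most $2K\le m$ calls, and a union bound completes the proof.
\end{proof}

The recursion in line~\ref{line:tail} produces a sequence of phases. Their sizes are strictly decreasing, lie between $m_0$ and $m$, and $m_0\ge3$. By the induction hypothesis, Lemma~\ref{lem:phase} applies to each of these phases. Hence $\Solve$ fails with probability at most
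\[ \sum_{s\ge3}s^{-2}<\frac12\,. \]
This proves (iii) and completes the proof of Theorem~\ref{thm:solve}. \qed

\section{Demand Queries and Cardinality Constraints}

We now derive the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We break ties as described in Section~2 and call $\Shrink(\omega,t)$ with $t:=\lceil10\log n\rceil$. By Theorem~\ref{thm:solve}, Lemma~\ref{lem:shrink} applies with $h=\log(2n/k)$. The number of rounds is at most
\[ h\,(20\,g(8k)+1)=O\big(k^{\alpha}\log(2k)\log(2n/k)\big)\,, \]
and the number of queries is $O((k^4+kn)\log^2n)$. The failure probability is at most $n^{-4}\log(2n)\le n^{-3}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $f(X):=v(X)-\sum_{i\in X}p_i$, where $p=0$ in part~(2). In part~(1), put $k:=n$. For every $j\in[k]$, the restriction of $f$ to the $j$-subsets of $[n]$ is a finite valuated matroid. We run the algorithm of Theorem~\ref{thm:main} for all $j\in[k]$ in parallel. In one more round, we compare the $k$ answers and the empty set, and we return the best of them. All queried sets have size at most $k$, and the failure probability is at most $k\,n^{-3}\le n^{-2}$.

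For $j\le k$ we have $\log(2n/j)\le\log(2n/k)\,(1+\log(k/j))$, and the function $x\mapsto x^{\alpha}(1+\log(1/x))$ is bounded on $(0,1]$. It follows that $j^{\alpha}\log(2n/j)=O(k^{\alpha}\log(2n/k))$. Every run thus ends within $O(k^{\alpha}\log(2k)\log(2n/k))$ rounds. For $k=n$ this is $O(n^{\alpha}\log n)$.
\end{proof}

The proof uses only that each restriction of $v$ to the sets of a fixed size satisfies~\eqref{eq:exc}. Corollary~\ref{cor:main} therefore holds for all set functions with this property, whether or not they are monotone or submodular.

\begin{thebibliography}{99}

\bibitem{AADDLM19} P.~Afshani, M.~Agrawal, B.~Doerr, C.~Doerr, K.~G. Larsen, and K.~Mehlhorn. The query complexity of a permutation-based variant of Mastermind. \emph{Discrete Applied Mathematics}, 260, 2019.

\bibitem{BS18} E.~Balkanski and Y.~Singer. The adaptive complexity of maximizing a submodular function. In \emph{Proc.\ STOC}, 2018.

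\bibitem{Clarkson95} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 42, 1995.

\bibitem{DW90} A.~W.~M. Dress and W.~Wenzel. Valuated matroids: a new look at the greedy algorithm. \emph{Applied Mathematics Letters}, 3, 1990.

\bibitem{FY03} S.~Fujishige and Z.~Yang. A note on Kelso and Crawford's gross substitutes condition. \emph{Mathematics of Operations Research}, 28, 2003.

\bibitem{GW01} B.~G\"artner and E.~Welzl. A simple sampling lemma: analysis and applications in geometric optimization. \emph{Discrete \& Computational Geometry}, 25, 2001.

\bibitem{Karger98} D.~R. Karger. Random sampling and greedy sparsification for matroid optimization problems. \emph{Mathematical Programming}, 82, 1998.

\bibitem{KKT95} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{Journal of the ACM}, 42, 1995.

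\bibitem{KUW88} R.~M. Karp, E.~Upfal, and A.~Wigderson. The complexity of parallel search. \emph{Journal of Computer and System Sciences}, 36, 1988.

\bibitem{KC82} A.~S. Kelso and V.~P. Crawford. Job matching, coalition formation, and gross substitutes. \emph{Econometrica}, 50, 1982.

\bibitem{KQBS20} R.~Kupfer, S.~Qian, E.~Balkanski, and Y.~Singer. The adaptive complexity of maximizing a gross substitutes valuation. In \emph{Proc.\ NeurIPS}, 2020.

\bibitem{Murota03} K.~Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.

\bibitem{MS99} K.~Murota and A.~Shioura. M-convex function on generalized polymatroid. \emph{Mathematics of Operations Research}, 24, 1999.

\bibitem{PL17} R.~Paes Leme. Gross substitutability: an algorithmic survey. \emph{Games and Economic Behavior}, 106, 2017.

\bibitem{Shioura98} A.~Shioura. Minimization of an M-convex function. \emph{Discrete Applied Mathematics}, 84, 1998.

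\end{thebibliography}

\end{document}
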